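# Rainbow paths in 1-factorised digraphs, and sequencings of large subsets of arbitrary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For large $d$, every $d$-regular digraph that is properly edge-coloured with $d$ colours has a rainbow path with $d-1$ edges. Unless all its components are nearly complete, it has a rainbow path or cycle using all $d$ colours. We deduce that every sufficiently large finite set of non-identity elements of any group has a sequencing.

## 1. Introduction

Let $S$ be a set of $d$ non-identity elements of a group $G$. For an ordering $s_1,\dots,s_d$ of $S$, put $p_0=1$ and $p_i=s_1\cdots s_i$. The ordering is *valid* if $p_1,\dots,p_d$ are distinct. It is a *sequencing* if $p_0,\dots,p_d$ are distinct, except that possibly $p_0=p_d$. Graham conjectured that valid orderings always exist in $\mathbb F_p$. Conjectures of Alspach ask for sequencings in abelian groups (see [AL]).

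### Previous results

Bedert, Bucić, Kravitz, Montgomery and Müyesser [BBKMM] found valid orderings for all sufficiently large $S\subseteq\mathbb F_2^n\setminus\{0\}$, and in every finite group when $|S|\ge |G|^{1-c}$. Pham and Sauermann [PS] completed the proof of Graham's conjecture for large primes. Large subsets of finite abelian groups were settled by Kuang and Wang [KW] and in [A]. The recent preprint [F] treats finite groups. I have not seen its full text, and I regard valid orderings of large subsets of finite groups as known. Sequencings are known, for example, for $d\le20$ in abelian groups [CDFV], and when $S$ is almost all of a large finite group [MP].

The problem has a version without groups. A *$d$-system* is a nonempty digraph, finite or infinite, whose edges are coloured with $d$ colours so that each vertex has exactly one in-edge and one out-edge of each colour. Loops and parallel edges are forbidden, but opposite edges are allowed. Cayley digraphs are $d$-systems. So are properly $d$-edge-coloured $d$-regular graphs, with each edge directed both ways. Paths and cycles are directed, and are *rainbow* if no colour repeats.

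Schrijver conjectured that properly edge-coloured $d$-regular graphs have rainbow paths with $d-1$ edges. Bucić, Frederickson, Müyesser, Pokrovskiy and Yepremyan [BFMPY] asked the same for digraphs. The best general bound, even with $d$ colours, is $d-o(d)$. It is due to [BFMPY] for graphs and Wilson [W] for digraphs. Bowtell, Montgomery, Müyesser and Pokrovskiy [BMMP] obtained the exact bound for large complete graphs and large complete $d$-systems.

### New results

**Theorem 1.** There is $d_0$ such that the following hold for every $d$-system with $d\ge d_0$.

(a) There is a rainbow path with $d-1$ edges.

(b) If some component has at least $d+d^{299/300}$ vertices, there is a rainbow path or cycle with $d$ edges.

**Corollary 2.** There is $d_1$ such that, in every group, finite or infinite, every finite set of at least $d_1$ non-identity elements has a sequencing.

Part (a) settles the $d$-colour case of Schrijver's conjecture and its directed version for large $d$. Applied to Cayley graphs of $\mathbb F_2^n$, it is the main theorem of [BBKMM]. Zero-sum subsets of abelian groups show that (a) is sharp and that cycles must be allowed in (b). Corollary 2 replaces valid orderings by sequencings and includes infinite groups. Small $d$, and colourings with more than $d$ colours, are not treated.

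The main work is (b), whose proof uses only standard concentration inequalities. Results of [BMMP], [J] and [MP] enter only for nearly complete digraphs, in Sections 6 and 7.

### Method

We grow the path from the middle. Two walkers each receive a random half of the colours. The last colours of one walker then look, to that walker, like a fresh sample from a pool of about $d/2$ colours. This replaces the anticoncentration estimates used for groups.

Section 3 combines the martingale weights familiar from the semi-random method with the soft local times of Popov and Teixeira [PT]. Section 4 interleaves leftover and flexible colours, as in [BBKMM], and uses a second moment count like that for oriented percolation on the cube [FP].

## 2. Set-up

Throughout, $d$ is large. Let $V$ be the vertex set, which we may assume countable, and $S$ the colour set. Write $vs$ for the out-neighbour of $v$ in colour $s$, and extend this notation to words. Each colour permutes $V$, so

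$$s\mapsto vsw\quad\text{is injective for every vertex } v \text{ and word } w. \tag{1}$$

Distances and components refer to the underlying undirected graph. Besides the inequalities of Chernoff, Azuma and McDiarmid, we use three tools.

**(T1)** Let $X_i\in[0,C]$ be adapted, with conditional means $\mu_i$, and let $0<\xi\le1$. With probability at least $1-e^{-\xi^2/C}$, all partial sums satisfy $\sum X_i\le(1+\xi)\sum\mu_i+\xi$. This holds because $\exp\big(\frac\xi C\sum(X_i-(1+\xi)\mu_i)\big)$ is a supermartingale.

**(T2)** (Talagrand [T].) Let $\mathcal G,\mathcal B$ be events in a finite product space. Suppose that for each $z\in\mathcal G$ there is a nonzero vector $\nu\ge0$ with $\sum_{x:z_x\ne z'_x}\nu_x\ge t\|\nu\|_2$ for all $z'\in\mathcal B$. Then $\mathbb P(\mathcal G)\mathbb P(\mathcal B)\le e^{-t^2/4}$.

**(T3)** Suppose an algorithm reads independent labels adaptively. A set of labels is *touched* just before the first of them is read. Given the history at that moment, its labels still have their original distribution. If at most $M$ sets from a family are ever touched, we may therefore list them in order of touching and take a union bound over the $M$ positions.

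We deduce Theorem 1(b) from the following statement.

**Proposition 3.** In a $d$-system, let $A_0$ be a set of at most four vertices, let $o_1,o_2\in A_0$, and let $U_1,U_2\subseteq V\setminus A_0$. Assume one of the following:

- **(A)** $\rho=d^{-1/250}$, $\varepsilon=\rho\log d$, and every set of $d$ vertices spans at most $(1-\varepsilon)d^2$ edges.
- **(B)** $\rho=1/\log d$, $\varepsilon=0$, and $U_1\cap U_2=\emptyset$.

Put $\eta=\rho^{50}$. Suppose every vertex of $U_1\cup\{o_1\}$ has at least $(1-\eta)d$ out-neighbours in $U_1$, and every vertex of $U_2\cup\{o_2\}$ has at least $(1-\eta)d$ in-neighbours in $U_2$.

Then there are paths $P_1$ starting at $o_1$ and $P_2$ ending at $o_2$ that together use each colour exactly once. The path $P_i$ meets $A_0$ only in $o_i$. Outside $A_0$ the paths are disjoint, except that the end of $P_1$ may equal the start of $P_2$.

*Proof of Theorem 1(b).* Restrict to the large component and put $\varepsilon_0=d^{-1/250}\log d$. If every $d$-set spans at most $(1-\varepsilon_0)d^2$ edges, apply case (A) with $A_0$ a single vertex and $U_1=U_2=V\setminus A_0$.

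Otherwise some $d$-set $K$ spans more edges. By regularity, fewer than $2\varepsilon_0d^2$ edges cross between $K$ and $V\setminus K$. Let $E$ be the set of vertices incident with more than $d/\log^{51}d$ crossing edges. Then $|E|\le4\varepsilon_0d\log^{51}d<d^{299/300}$. So $X=K\setminus E$ and $Y=V\setminus(K\cup E)$ are nonempty. Each induces a digraph with all in- and out-degrees at least $d-2d/\log^{51}d$.

For each vertex $v$, choose $\mathrm{in}(v),\mathrm{out}(v)\in\{X,Y\}$ containing at least $d/3$ of its in-neighbours and out-neighbours, respectively. Both equal $X$ on $X$, and both equal $Y$ on $Y$. By connectivity, either some $v$ has $\mathrm{in}(v)\ne\mathrm{out}(v)$, or some edge $uv$ has $\mathrm{in}(u)\ne\mathrm{out}(v)$. Extend this vertex or edge at both ends. We get a rainbow path $P_0$ with at most three edges, from one of $X,Y$ to the other.

Let $A_0=V(P_0)$, and let $o_2,o_1$ be the start and end of $P_0$. Let $U_i$ be the one of $X,Y$ containing $o_i$, with $A_0$ removed. Delete the colours of $P_0$ and apply case (B) to the remaining system. Then $P_2P_0P_1$ is the required path or cycle. ∎

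### The random choices

Sections 3–5 prove Proposition 3. Give the colours independent uniform values $\lambda(s)\in(0,1)$. Put $p=\frac12-\frac\varepsilon8+2\rho$. Independently label each vertex with one of the following classes:

- twelve *reserved* classes, each with probability $\rho$;
- in case (A), classes $W_1,W_2$, each with probability $p$; in case (B), a single class $W_1=W_2$ with probability $p$;
- a class $O$, with the remaining probability $\gamma$.

In both cases $\gamma/\rho\to\infty$, and $U_1\cap W_1$ is disjoint from $U_2\cap W_2$.

Walker 1 builds $P_1$. Walker 2 builds $P_2$ in the same way, using the reversed digraph and $1-\lambda$. Each walker owns two triples of reserved classes. Until the last step we analyse walker 1 alone and write $o,U,W$ for $o_1,U_1,W_1$.

## 3. Using most of the colours

**Lemma 4.** Let $1/3\le T\le1/2$. There is a randomised algorithm that, with probability $1-o(1)$, finds a rainbow path from $o$ with at least $(T-2\rho^{49})d$ edges. Its other vertices lie in $U\cap W$, and its colours satisfy $\lambda(s)\le T$. The algorithm reads at most $d^{3/2}$ vertex labels. It uses $\lambda$ only through comparisons with numbers at most $T$.

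*Proof.* Put $\theta=d^{-1/2}$, $\xi=d^{-1/5}\le\eta$ and $B=2/\rho$.

Every colour and vertex has a *load* $\ell$, initially $0$, and a *weight*. An unused colour has weight $b(s)=1/(1-\ell(s))$, and a used colour has weight $0$. The weight of a vertex is

$$a(x)=\begin{cases}1&\text{if }x\in U\text{ is uninspected},\\ 1/(p-\ell(x))&\text{if }x\in U\cap W\text{ is inspected and unvisited},\\ 0&\text{otherwise.}\end{cases}$$

One *tick*, with the walker at $v$, is as follows.

1. Choose $s\in S$ uniformly. Inspect $x=vs$, that is, reveal whether $x\in W$.
2. Let $\alpha=a(x)$ and $\beta=b(s)$ be the weights after inspection. Add $\theta\alpha$ to $\ell(s)$ and $\theta\beta$ to $\ell(x)$.
3. If $s$ is unused and now $\lambda(s)\le\ell(s)$, move to $x$, using $s$.

Run $N=\lfloor(T-\rho^{49})d/\theta\rfloor\le d^{3/2}$ ticks. Stop early, between ticks, if a colour load exceeds $T-\eta$, a vertex load exceeds $p-\rho$, or there has been no move for $d^{3/5}$ ticks. Thus colour loads never exceed $T$, and always $b\le2$ and $a\le B$. Let $v_t$ be the position after $t$ ticks. All estimates below apply up to and including the stopping time.

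Given the history, the values $\lambda(s)$ of unused colours are independent and uniform on $(\ell(s),1)$. So step 3 moves with probability $\pi=\theta\alpha\beta$. If it moves, both weights become $0$. Otherwise both are divided by $1-\pi$. Inspection also preserves the mean of $a(x)$. Hence, given the history and $s$:

> Only $a(x)$ and $b(s)$ can change, and each keeps its conditional mean. The probability of moving is $\theta a(x)b(s)$, computed at the start of the tick.

The walker moves only to vertices of positive weight, so it traces a rainbow path into $U\cap W$. Each concentration estimate below fails with probability $\exp(-d^{\Omega(1)})$ and is used $d^{O(1)}$ times. We assume that all of them hold.

**Step 1: weighted sums hardly change.** For $r\in S$ and $y\in V$, define

$$f_r(u)=a(ur),\qquad g_y(u)=\sum_{s:\,us=y}b(s),\qquad h_y(u)=\frac{|N^+(u)\cap N^-(y)|}{d}.$$

The sum defining $g_y$ has at most one term. For $f\in\{1,f_r,g_y,h_y\}$, put

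$$Lf(v)=\frac1d\sum_s b(s)\,a(vs)\,f^s(vs),$$

where $f^s$ is $f$ evaluated with $b(s)$ and $a(vs)$ replaced by $0$. Also put $\bar b=\frac1d\sum_sb(s)$.

Each of these expressions is $1/d$ times a sum of at most $d$ terms. Each term is a constant in $[0,1]$ times a product of at most three different weights, and each weight occurs in at most two terms. So one tick changes the expression by $O(B^3/d)$.

A term has nonzero conditional drift only when it contains both $b(s)$ and $a(v_ts)$ for the chosen $s$. This happens for at most two pairs $(v_t,s)$. The walker spends $O(d^{3/5})$ ticks at each vertex, and chooses a given $s$ with probability $1/d$. So the total absolute drift of the expression is $O(B^3d^{-2/5})=o(\xi)$.

Apply Azuma's inequality from each time $t$, to $\bar b$ and to all expressions with $v,y$ within distance $6$ of $v_t$. Each stays within $\xi$ of its value at time $t$, with failure probability $\exp(-\Omega(d^{1/10}/B^6))$. In particular $|\bar b-1|\le\xi$ throughout.

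Let $\tau_v$ be the first time the walker is within distance $3$ of $v$. At that time every vertex within distance $2$ of $v$ is uninspected. So then $Lf_r(v)\le\bar b$, and $L1(v)\ge\bar b-2\eta$ if $v\in U\cup\{o\}$. Consequently, at all times,

$$L1(v_t)\ge1-O(\eta),\qquad Lf_r(v_t)\le1+O(\eta). \tag{2}$$

Fix $y$ for which $\tau_y$ occurs; all other vertices keep load $0$. Let $b^*=1/(1-\max_s\ell(s))$, evaluated at time $\tau_y$. The expressions $Lg_y(v)$ and $Lh_y(v)$ vanish unless $v$ is within distance $3$ of $y$. They involve only vertex weights within distance $2$ of $y$. Also, with $K=N^-(y)$,

$$\frac1d\sum_sh_y(vs)\le\frac1d\sum_{u\in K}h_y(u)+\frac{|N^+(v)\setminus K|}{d}\le(1-\varepsilon)+(1-h_y(v)).$$

Hence, from time $\tau_y$ on, every $v$ satisfies

$$\begin{aligned}Lg_y(v)&\le\min\{b^*,(b^*)^2h_y(v)\}+O(\eta),\\ Lh_y(v)&\le b^*(2-\varepsilon-h_y(v))+O(\eta).\end{aligned} \tag{3}$$

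**Step 2: time averages.** For an interval $I$ of ticks, write $[\phi]=\frac\theta d\sum_{t\in I}\phi(v_t)$, using the weights at time $t$. Intervals start at $0$ when we consider $f_r$, and at $\tau_y$ when we consider $g_y$ or $h_y$.

Let $f$ be one of these three functions. Its value at a fixed vertex is a constant or a single weight, so it has no drift. A move along $s$ contributes the further change $f^s(v_ts)-f^s(v_t)$, and $f^s(v_t)=f(v_t)$ for all but at most one $s$. So the conditional drift of $f(v_t)$ is

$$\theta\big(Lf(v_t)-f(v_t)\,L1(v_t)\big)+O(\theta B^3/d).$$

Since $0\le f\le B$, Azuma's inequality gives $[f\cdot L1]=[Lf]+O(\xi)$. With (2) and (3), this yields

$$[f]\le[Lf]+O(\eta). \tag{4}$$

**Step 3: loads.** The increments of $\ell(r)$ and $\ell(y)$ are at most $\theta B$. Their conditional means are $\frac\theta df_r(v_t)$ and $\frac\theta dg_y(v_t)$. By (T1), (2) and (4), every colour load at time $t$ is at most $\theta t/d+O(\eta)<T-\eta$.

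Put $u=\theta\tau_y/d$. Then $b^*\le1/(1-u)+O(\eta)$, and $[1]\le\frac12-u$ on intervals starting at $\tau_y$. By (T1), (3) and (4),

$$\ell(y)\le\frac{1/2-u}{1-u}+O(\eta)\le\frac12-\frac u2+O(\eta).$$

Applying (3) and (4) to $h_y$, and using $b^*\ge1$, gives $2[h_y]\le b^*(2-\varepsilon)[1]+O(\eta)$. Therefore also

$$\ell(y)\le(b^*)^2[h_y]+O(\eta)\le\frac{(1-\varepsilon/2)(1/2-u)}{(1-u)^3}+O(\eta)\le\frac{1-\varepsilon/2}{2(1-u)}+O(\eta).$$

Use the first bound if $u\ge\varepsilon/4$, and the second otherwise. In both cases $\ell(y)\le\frac12-\frac\varepsilon8+O(\eta)<p-\rho$.

Finally, by (2), each tick moves with conditional probability at least $(1-O(\eta))\theta$. A run of $d^{3/5}$ such ticks without a move has probability $\exp(-\Omega(d^{1/10}))$. So the algorithm does not stop early. By Azuma's inequality it makes at least $\theta N-O(\eta d)\ge(T-2\rho^{49})d$ moves. ∎

## 4. Ordering a batch of colours

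Put $m=\lceil\rho^{-13}\rceil$, so that $\log^{13}d\le m\le d^{0.06}$. Fix $Q\subseteq S$ with $q=|Q|\ge d/3$, and three reserved classes $Z^f,Z^c,Z^b$.

A *batch* is a tuple $F=(f_1,\dots,f_m,c_1,\dots,c_{m-1})\in Q^{2m-1}$. A *list* is a tuple $\mathbf b=(b_1,\dots,b_r)$ of colours with $0\le r\le m-1$. Given a vertex $v$, a list, and a permutation $\sigma$ of $[m]$, let $P(F,\sigma)$ be the walk from $v$ along the word

$$f_{\sigma(1)}\,c_1b_1\,f_{\sigma(2)}\,c_2b_2\cdots c_{m-1}b_{m-1}\,f_{\sigma(m)},$$

where $b_i$ is omitted for $i>r$. The *type* of a vertex on this walk is $f$, $c$ or $b$, according to the letter entering it. The walk is *open* if it is a path, each internal vertex lies in the class of its type, and its last vertex lies in none of the twelve reserved classes.

**Lemma 5.** Fix $v$ and $\mathbf b$. Let $F,\sigma,\sigma'$ be independent and uniform. Obtain $\tilde F$ from $F$ by independently resampling a fixed, possibly empty, set of the $f_i$. If $P(F,\sigma)$ and $P(\tilde F,\sigma')$ are both paths, let $I$ count their common internal vertices that have the same type on both. Otherwise let $I=0$. Then $\mathbb E\rho^{-2I}\le1+O(\rho)$.

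*Proof.* Let $y_i,y_i'$ be the vertices the two walks reach just after their $i$th $f$-letters. Level $0$ consists of $y_1,y_1'$. For $i\geq1$, level $i$ consists of the at most six vertices entered by $c_i$, by $b_i$, and by the next $f$-letter.

Let $N_1$ count the levels containing a vertex that also occurs at a lower level. Let $N_2$ count the $i\in[m-1]$ with $y_i=y_i'$. A coincidence of the same type within a level occurs at the same position in both words, and forces the corresponding equality $y_i=y'_i$. Thus $I\le6N_1+3N_2$. By Cauchy–Schwarz, it suffices to show that $\mathbb E\rho^{-24N_1}$ and $\mathbb E\rho^{-12N_2}$ are $1+O(\rho)$.

Expose $c_1,c_2,\dots$ in order, after everything else. By (1), level $i$ meets a lower level with conditional probability at most $36m/q$. Hence

$$\mathbb E\rho^{-24N_1}\le(1+36m\rho^{-24}/q)^m=1+O(\rho).$$

For $N_2$, condition on $\sigma$, the $c_i$ and the resampled values. Rename indices so that $\sigma$ is the identity. Fix $0=i_0<i_1<\dots<i_j<i_{j+1}=m$, and put $J_l=(i_{l-1},i_l]$. We bound the probability of the event $E$ that $y_{i_l}=y'_{i_l}$ for all $1\le l\le j$.

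First fix $\sigma'$ too. Call $J_l$ *moved* if $\sigma'(J_l)\ne J_l$, and let $n$ be the number of moved intervals. Since $n\ne1$, at least $n/2$ of them have $l\le j$. For each such $l$, choose a *pivot* $p_l\in J_l\setminus\sigma'(J_l)$.

Let $w_l$ be the part of the second word after its $i_{l-1}$th $f$-letter, up to and including its $i_l$th. With $y_0=v$, the event $E$ implies

$$E_l:\quad y_{i_{l-1}}w_l=y_{i_l}.$$

This event depends only on the $f_i$ with $i\le i_l$ or $i\in\sigma'(J_l)$. Its left side does not depend on $f_{p_l}$, and its right side is injective in $f_{p_l}$ by (1).

Join two of these indices $l,l'$ if $p_l\in\sigma'(J_{l'})$. Each $l$ creates at most one edge, so every subgraph has at most as many edges as vertices. The graph is therefore 3-colourable and has an independent set of size at least $n/6$. Expose the pivot letters of this set last, in increasing order. Each corresponding $E_l$ is decided when $f_{p_l}$ is exposed, and has conditional probability at most $1/q$. Thus $\mathbb P(E\mid\sigma')\le q^{-n/6}$.

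Now average over $\sigma'$. Disjoint intervals of lengths $a_1,a_2,\dots$, with sum $a$, are all unmoved with probability

$$\frac{(m-a)!}{m!}\prod_i a_i!\le\prod_i g(a_i),\qquad\text{where } g(x)=x!\,(e/m)^x.$$

Discard one longest interval $J_{l^*}$. The others have length at most $m/2$, and

$$\mathbb P(E)\le\mathbb E\prod_{l\ne l^*}\big(\mathbf 1[J_l\text{ unmoved}]+q^{-1/6}\big)\le\prod_{l\ne l^*}\big(g(|J_l|)+q^{-1/6}\big).$$

Since $g(x)\le ex(x/m)^x$ and $q\ge m^{12}$, we have $\sum_{1\le x\le m/2}(g(x)+q^{-1/6})=O(1/m)$. Expand $(1+\rho^{-12})^{N_2}$ as a sum over the sets $\{i_1,\dots,i_j\}$. This gives

$$\mathbb E\rho^{-12N_2}\le\sum_{j\ge0}(j+1)\big(O(\rho^{-12}/m)\big)^j=1+O(\rho).\qquad∎$$

From now on, $F'$ is obtained from a uniform batch $F$ by resampling each $f_i$ independently with probability $1/2$. Let $C$ be a large absolute constant.

Call $v$ *good* if the following holds for every list $\mathbf b$ and every $A\subseteq V$ with $|A|\le\rho^{40}d$. For all but a $C\rho$ fraction of batches $F$, one can select an open path $P(F,\sigma)$ avoiding $A\setminus\{v\}$, with last vertex $\mathrm{end}(F)$, in such a way that

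$$\mathbb P\big(\mathrm{end}(F)\text{ and }\mathrm{end}(F')\text{ are defined and equal}\big)\le Cd^{-1/2}. \tag{5}$$

Goodness depends only on $Q$ and on the reserved classes within distance $3m$ of $v$. We fix the selections by a rule depending only on these data, $v$, $\mathbf b$ and $A$.

**Lemma 6.** Each vertex $v$ is good with probability at least $1-e^{-\sqrt d}$.

*Proof.* Fix $\mathbf b$, and let $M$ be the number of internal positions of each walk. For a given labelling, define

$$\begin{aligned}X_F&=\rho^{-M}\,\mathbb P_\sigma(P(F,\sigma)\text{ is open}),\\ Y_F(x)&=\rho^{-M}\,\mathbb P_\sigma(P(F,\sigma)\text{ is open and ends at }x),\\ \nu_x&=\rho^{-M}\,\mathbb P_{F,\sigma}(P(F,\sigma)\text{ is open and contains }x)\quad(x\ne v).\end{aligned}$$

Put $\nu_v=0$ and $\chi=\mathbb E_{F,F'}\sum_xY_F(x)Y_{F'}(x)$. We estimate three expectations over the labelling.

First, expose the letters in word order. By (1) and looplessness, a random $P(F,\sigma)$ is a path with probability $1-O(m^2/q)$. So $\mathbb EX_F=1-O(\rho)$. Two paths are both open with probability at most $\rho^{2M-I}$. Lemma 5 therefore gives $\mathbb E(X_F-1)^2=O(\rho)$.

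Second, by (1), $P(F,\sigma)$ and $P(F',\sigma')$ have the same end with probability at most $2^{-m}+1/q$. Cauchy–Schwarz and Lemma 5 give $\mathbb E\chi=O(d^{-1/2})$.

Third, let $J$ count the common vertices, other than $v$, of two completely independent walks. Each random letter of the second walk determines at most two new vertices, and causes a hit with conditional probability at most $6m/q$. Hence

$$\mathbb E\|\nu\|_2^2\le\mathbb E[J\rho^{-J}]\le\mathbb E(2/\rho)^J-1\le\Big(1+\frac{24m}{\rho^2q}\Big)^{2m}-1=O(\rho^{-28}/d).$$

By Markov's inequality, there is a set $\mathcal G$ of labellings, of probability at least $1/2$, on which

$$\mathbb E_F(X_F-1)^2=O(\rho),\qquad\chi=O(d^{-1/2}),\qquad\|\nu\|_2^2\le\rho^{-29}/d.$$

Take $z\in\mathcal G$, with its vector $\nu$. Let $z'$ differ from $z$ on a set $\Delta$ with $\sum_{x\in\Delta}\nu_x\le\rho$. We claim that $z'$ satisfies the definition of goodness for $\mathbf b$.

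If $|A|\le\rho^{40}d$, then $\sum_{x\in A}\nu_x\le\rho$ by Cauchy–Schwarz. Keep only the $z$-open paths avoiding $(A\cup\Delta)\setminus\{v\}$. They are $z'$-open. Their contribution $X_F^*$ to $X_F$ satisfies $\mathbb E_F(X_F-X_F^*)\le2\rho$. So $X_F^*\ge1/2$ for all but an $O(\rho)$ fraction of batches.

For each such $F$, independently choose a surviving $\sigma$ uniformly. The end is $x$ with probability at most $2Y_F(x)$. So the left side of (5) has expectation at most $4\chi+\mathbb P(F=F')=O(d^{-1/2})$. Some choice satisfies (5), which proves the claim.

By (T2), goodness fails for $\mathbf b$ with probability at most $2\exp(-\rho^{31}d/4)$. A union bound over the at most $d^m$ lists finishes the proof. ∎

## 5. Proof of Proposition 3

Order the colours by $\lambda$. Give the first $n_1=\lceil d/2\rceil$ to walker 1. Give the other $n_2$ to walker 2, which reads the order backwards. Put $k=\lfloor\rho^{48}d/m\rfloor\ge\sqrt d$.

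For walker 1, let $n_0=n_1-(k+1)(2m-1)$. Let $Q$ consist of **all** colours except the first $n_0$, including those of walker 2. The last $(k+1)(2m-1)$ colours of walker 1 form consecutive batches $F_1,\dots,F_{k+1}$. Walker 2 makes the symmetric definitions.

**Step 1: the long path.** Apply Lemma 4 with $T=n_0/d-\eta$. Declare failure if it fails, or if more than $n_0$ colours have $\lambda(s)\le T$. This has probability $o(1)$. Put the unused colours among the first $n_0$ into a *buffer*. There are at most $3\rho^{49}d$ of them.

**Step 2: emptying the buffer.** Use the walker's first triple of reserved classes. For $j=1,\dots,k$, declare failure if the current endpoint is not good. Otherwise let $\mathbf b$ list as many buffer colours as possible, up to $m-1$. Let $A$ consist of $A_0$ and the vertices added so far in Step 2, so that $|A|\le3mk+4\le\rho^{40}d$.

- If a path is selected for $F_j$, append it without its last edge. Remove $\mathbf b$ from the buffer, and add the colour of the omitted edge.
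- Otherwise add all colours of $F_j$ to the buffer.

The walk remains a rainbow path. At the end, declare failure if the endpoint is not good for the walker's second triple.

To bound these failures, condition on $\lambda$ and on the colours drawn in the ticks. This fixes $Q$. The procedure reads $d^{O(m)}$ vertex labels, so it touches $d^{O(m)}$ balls of radius $3m$. By (T3) and Lemma 6, it meets an endpoint that is not good with probability at most $d^{O(m)}e^{-\sqrt d}=o(1)$.

To bound the buffer, condition instead on the vertex labels, the tick colours, the first $n_0$ colours in order, and the unordered set of all $\lambda$-values. This determines the outcome of Step 1, while the order of $Q$ remains uniform. Given the earlier batches, the next batch has total variation distance $O(m^2k/d)=o(\rho)$ from uniform on $Q^{2m-1}$. So a path is selected with conditional probability $1-O(\rho)$.

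Let $D=\max\{0,\lceil(|\text{buffer}|-1)/(m-2)\rceil\}$. A selected path changes $D$ to $\max\{D-1,0\}$. Otherwise $D$ increases by at most $3$. Put $\Phi=2^D-1$, and set $\Phi=0$ after a declared failure. Then

$$\mathbb E\Phi_{j+1}\le\tfrac12\mathbb E\Phi_j+O(\rho)(8\,\mathbb E\Phi_j+7)\le\tfrac34\mathbb E\Phi_j+O(\rho).$$

Initially $D=O(\rho k)$, so $\mathbb E\Phi_k=o(1)$. With probability $1-o(1)$, there is no failure and at most one colour remains in the buffer.

**Step 3: many ways to finish.** Let $F$ and $G$ be the last batches of the two walkers. For $\omega\in\{0,1\}^m$, form $F^\omega,G^\omega$ by exchanging their $i$th $f$-letters whenever $\omega_i=1$.

A *state* of walker 1 is a pair $\alpha=(v,\mathbf b)$, where $v$ is good for its second triple and $\mathbf b$ has length at most one. Use the selection for this triple with $A=A_0$, and put $e_\alpha(\omega)=\mathrm{end}(F^\omega)$ when this is defined. Let $\mu_\alpha(x)=\mathbb P_\omega(e_\alpha(\omega)=x)$. Call $\alpha$ *fine* if

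$$\mathbb P_\omega(e_\alpha(\omega)\text{ is undefined})\le10C\rho,\qquad\sum_x\mu_\alpha(x)^2\le10Cd^{-1/2}.$$

Define the same notions for walker 2, using $G^\omega$.

Under the last conditioning of Step 2, and given $F_1,\dots,F_k$, the actual state of walker 1 is fixed. The pair $(F,G)$ is within total variation distance $o(1)$ of uniform on $Q^{4m-2}$. For uniform $(F,G)$ and independent uniform $\omega,\omega'$, the pair $(F^\omega,F^{\omega'})$ has the distribution in (5).

By Markov's inequality, walker 1 therefore reaches a fine state with probability at least $4/5-o(1)$. The same holds for walker 2. So both do with probability at least $3/5-o(1)$.

**Step 4: finishing simultaneously.** Condition on $\lambda$, both walkers' tick colours, and the twelve reserved classes. This determines all fine states and their maps $e_\alpha$. The unreserved vertices still have independent labels, each equal to $O$ with probability $\gamma'=\gamma/(1-12\rho)$.

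Run both walkers, then read the labels in the ranges of the two resulting maps. The ranges of only $d^{O(m)}$ fine states are touched. Let $h_\alpha(\omega)$ indicate that $e_\alpha(\omega)$ is defined, and let $g_\alpha(\omega)$ indicate that it is defined and lies in $O$.

When the range of a fine state $\alpha$ is touched, $\mathbb E_\omega g_\alpha$ has conditional mean $(1-o(1))\gamma'$. Changing the label of $x$ alters it by at most $\mu_\alpha(x)$.

Now let $\alpha,\beta$ be fine states of different walkers, with the range of $\alpha$ touched no later than that of $\beta$. When the latter is touched,

$$\Psi=\mathbb E_\omega\big[g_\alpha(g_\beta-\gamma'h_\beta)\big]$$

has nonnegative conditional mean. Indeed, the label of $e_\beta(\omega)$ is unread, so a term has mean $\gamma'(1-\gamma')$ if the two ends coincide, and mean $0$ otherwise. Changing the label of $x$ alters $\Psi$ by at most $\mu_\alpha(x)+\mu_\beta(x)$.

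McDiarmid's inequality gives $\mathbb E_\omega g_\alpha\ge\gamma'/2$ and $\Psi\ge-\gamma'^2/4$, except with probability $\exp(-\Omega(\gamma^4\sqrt d))\le\exp(-d^{0.4})$. By (T3), with probability $1-o(1)$ these bounds hold for all touched states and pairs. For each such pair,

$$\mathbb E_\omega[g_\alpha g_\beta]\ge-\gamma'^2/4+\gamma'(\gamma'/2-10C\rho)>0,$$

because $\gamma/\rho\to\infty$.

So with positive probability both actual states are fine, and some $\omega$ puts both ends in $O$. Append the selected paths for $F^\omega$ and $G^\omega$ in full. Every colour is now used exactly once.

The vertices added in Step 1 lie in the disjoint sets $U_i\cap W_i$. The later internal vertices lie in four disjoint triples of reserved classes. The two ends lie in $O$, and all added vertices avoid $A_0$. Hence only the two ends can coincide. This proves Proposition 3. ∎

## 6. Nearly complete digraphs: proof of Theorem 1(a)

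By (b), we may assume that the system has fewer than $d+d^{299/300}$ vertices. This is the regime of [BMMP]. We follow their Hamilton router method and claim no novelty for this section.

Restrict to any $d$ vertices. All in-degrees, out-degrees and colour class sizes are then at least $d-d^{299/300}$. We find a rainbow Hamilton path in this digraph.

We use three known results. In the first two, $c\in(0,1/300)$ is a small absolute constant and $q\in(0,1/3)$ is fixed. The sets $X,Y$ are disjoint binomial random vertex sets of our digraph, and $C$ is an independent binomial random colour set. All three densities lie in $[2q/3,q]$. The conclusions hold with probability $1-o(1)$.

**(N)** [BMMP, Theorem 2.7]. For all disjoint $X'\supseteq X$, $Y'\supseteq Y$ and all $C'\supseteq C$, each of size $\lfloor qd\rfloor$, there is a rainbow matching from $X'$ to $Y'$, with colours in $C'$, of size at least $qd-d^{1-2c}$.

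**(R)** [BMMP, Theorem 2.1], based on Montgomery [M]. Suppose the three densities are equal. Let $X',Y',C'$ each have symmetric difference at most $d^{1-c}$ with $X,Y,C$ respectively. If $X',Y'$ are disjoint and $|X'|=|Y'|\le|C'|$, there is such a matching of size $|X'|-1$.

**(J)** Janzer [J, Section 2]. Let a graph have $n$ nodes, maximum degree $\Delta$, and $H$ closed walks of length $6$. Suppose there are symmetric conflict relations on its nodes and on its edges. Suppose each node has $O(1)$ neighbours conflicting with any given node, and $O(1)$ incident edges conflicting with any given edge. Then $O(\Delta^{1/2}n^{1/6}H^{5/6})$ of these walks have a conflict between two different positions.

A *switch* consists of distinct vertices $a_i,a_i',b_i,b_i'$ $(i=1,2,3)$ such that the matchings $\{a_ib_i,a_i'b_i'\}_{i}$ and $\{a_ib_i',a_i'b_i\}_{i}$ are rainbow with the same six colours.

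**Lemma 7.** Every subdigraph with $\Omega(d^2)$ edges contains a switch.

*Proof.* Keep $\Omega(d^2)$ edges going from a set $A$ to a disjoint set $B$. Form a graph whose nodes are ordered pairs of distinct vertices of $A$ and ordered pairs of distinct colours. Join $(a,a')$ to $(s,s')$, with label $b$, if $ab,a'b$ are kept edges of colours $s,s'$.

This graph has at most $2d^2$ nodes, maximum degree at most $d$, and $\Omega(d^3)$ edges by convexity. So $H=\Omega(d^6)$. Let nodes conflict if they share an entry, and edges if they share a label. By (J), some closed 6-walk has no conflict.

Write this walk so that $(a_i,a_i')$ is joined to $(s_i,s_i')$ by $b_i$ and to $(s_{i+1},s_{i+1}')$ by $b_i'$, with indices modulo $3$. Both matchings then use exactly the six colours $s_i,s_i'$. ∎

Let $K$ be a large constant, $q=1/(K+27)$ and $r=\lfloor qd\rfloor$. Randomly partition the vertices into $V_0,\dots,V_K$ and a reserve. Independently partition the colours into $C_0,\dots,C_{K-1}$ and a reserve. Give $V_0,V_K,C_0$ density $q-d^{-1/3}$, and the other numbered sets density $3q/4$. Both reserves have density at least $1/5$.

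By (N), (R) and McDiarmid's inequality, we can fix an outcome with the following properties.

- Every numbered set has size at most $r$, and $V_0,V_K,C_0$ have size $r-O(d^{2/3})$.
- (N) holds for $(V_i,V_{i+1},C_i)$, $1\le i<K$, and (R) holds for $(V_K,V_0,C_0)$.
- Every vertex has at least $q^2d/2$ in-edges from $V_K$ with colours in $C_0$.
- At least $d^2/200$ edges have their ends and colour in the reserves.
- Every ordered pair of distinct vertices is joined by at least $d^2/4000$ rainbow three-edge paths whose internal vertices and colours are in the reserves.

For the last property, note that each pair is joined by $(1-o(1))d^2$ rainbow three-edge paths, and each other vertex or colour lies on at most $3d$ of them.

Enlarge $V_0,V_1$ to size $r$ from the reserve. Greedily find $r$ switches in the reserves, indexed modulo $r$, with disjoint vertices and colours. Using three-edge links, greedily build $r$ disjoint paths from $V_0$ to $V_1$ whose union is rainbow. Call them *wires*. Wire $j$ traverses $a_1b_1,a_2b_2,a_3b_3$ of switch $j$, and then $a_1'b_1',a_2'b_2',a_3'b_3'$ of switch $j-1$. It has $27$ edges. These choices are possible for large $K$, since they consume at most $60qd$ vertices and colours in total.

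Enlarge all the other numbered sets to size $r$, using what is left of the reserves. This is possible because $(K+27)r\le d$, and it leaves $O(K)$ elements. Add the matchings supplied by (N). We obtain a spanning rainbow union of disjoint paths. It has $r-O(Kd^{1-2c})$ paths from $V_0$ to $V_K$, and $O(Kd^{1-2c})$ other components. Greedily append each other component to a different one of those paths, using distinct colours of $C_0$.

Now every component contains a wire. The sets of ends, starts and unused colours have equal size, because there are $d$ vertices and $d$ colours. They differ from the original $V_K,V_0,C_0$ in at most $d^{1-c}$ elements. Add the matching from (R), and one dummy edge from the unmatched end to the unmatched start. The result is a cover by disjoint cycles, each containing a wire.

Exchanging the two matchings of a switch replaces its subpaths $a_1\leadsto b_3$ and $a_1'\leadsto b_3'$ by subpaths $a_1\leadsto b_3'$ and $a_1'\leadsto b_3$, with the same vertices and colours overall. If the subpaths lay on different cycles, this merges those cycles. Go through the switches, exchanging whenever this merges two cycles. Consecutive wires end up on the same cycle, so a single cycle remains. Deleting the dummy edge gives a rainbow path with $d-1$ edges. ∎

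## 7. Proof of Corollary 2

Let $H=\langle S\rangle$ and $d=|S|$. The Cayley digraph of $H$ is a connected $d$-system. The colours along a rainbow path or cycle with $d$ edges form a sequencing. By Theorem 1(b), we may assume that $H$ is finite and $|S|\ge|H|-|H|^{299/300}$.

We use a result of Müyesser and Pokrovskiy [MP], in the form established in the proof of [BBKMM, Theorem A.2]:

> Fix $\delta>0$. Let $H$ be a sufficiently large finite group, and let $S\subseteq H\setminus\{1\}$ satisfy $|S|\ge|H|-|H|^{1-\delta}$. Then the Cayley digraph has a rainbow path with $|S|$ edges, unless $H$ is abelian and the product of the elements of $S$ is $1$.

Take $\delta=1/400$. In the exceptional case, apply the result to $S\setminus\{s\}$ for any $s\in S$. The edge of colour $s$ closes the resulting path into a rainbow cycle. ∎
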